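\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\begin{frontmatter}
\title{The generalized Abreu Equation on convex bodies, and counterexamples to Donaldson's toric conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any bounded convex domain we prove that the generalized Abreu Equation is solvable exactly when it is uniformly $K$-stable, and we estimate the solution. Uniformity cannot be dropped: we construct $K$-stable Delzant polytopes whose K\"ahler classes contain no metric of constant scalar curvature.
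\end{abstract}

\begin{keyword}
Interior estimates \sep generalized Abreu Equation \sep $K$-stability
\MSC[2020] 53C55 \sep 35J96 \sep 14M25
\end{keyword}
\end{frontmatter}

\section{Introduction}

On a toric manifold, the search for a K\"ahler metric of constant scalar curvature (cscK) reduces to a fourth order equation on the moment polytope \cite{Ab}. Donaldson \cite{D1} conjectured that this equation is solvable exactly when the polytope is $K$-stable, and proved the conjecture for surfaces \cite{D3}. We study the weighted equation that arises for toric fibrations \cite{D4},
\begin{equation}\label{abreu}
\frac1{\D}\sum_{i,j}\frac{\p^2(\D u^{ij})}{\p\xi_i\p\xi_j}=-A,\qquad (u^{ij})=(u_{ij})^{-1}.
\end{equation}
Extending \cite{D2,CHLS}, Li, Lian and Sheng \cite{LLS} obtained interior estimates for \eqref{abreu}. They assume that the domain is a uniformly $K$-stable polytope, that $\D$ and $A$ are smooth, and that a solution with Guillemin's boundary conditions is given.

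Existence on uniformly $K$-stable Delzant polytopes is now known, through the work of Chen and Cheng \cite{CC} and its extensions \cite{LLS2,DJL,HL,JP}. Y.~Liu \cite{LiuY} has recently obtained singular cscK metrics on polarized klt varieties with coercive Mabuchi functional. These results rely on an underlying K\"ahler space, which a general polytope does not have. For a general convex body, Berman and Berndtsson \cite{BB} solved the K\"ahler--Einstein case, in which the boundary measure is a cone measure and \eqref{abreu} reduces to a second order equation.

Here $\Delta\subset\R^n$, $n\ge2$, is any bounded open convex set, and $d\sigma=\sigma\,dS$ is a measure on $\p\Delta$. The functions $\sigma$ and $A$ need only be measurable, and $\D$ is Lipschitz. We assume that, for some $K\geq1$,
\begin{equation}\label{data}
B_{1/K}\subset\Delta\subset B_K,\qquad K^{-1}\le\D,\sigma\le K,\qquad |\nabla\D|,|A|\le K,
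\end{equation}
and put
\[
\LL_A(\varphi)=\int_{\p\Delta}\varphi\D\,d\sigma-\int_\Delta A\varphi\D\,d\xi .
\]
By a \emph{solution} we mean $u\in C(\bar\Delta)\cap C^2(\Delta)$ with $(u_{ij})>0$ such that
\begin{equation}\label{weak}
\int_\Delta u^{ij}\varphi_{ij}\D\,d\xi=\LL_A(\varphi)\qquad\text{for all }\varphi\in C^2(\R^n)\text{ and for }\varphi=u.
\end{equation}
Repeated indices are summed. This is \eqref{abreu} together with its natural boundary conditions. On a Delzant polytope, a solution of \eqref{abreu} with Guillemin's boundary conditions satisfies \eqref{weak}, by Donaldson's integration by parts (\cite[Lemma 3.3.5]{D1}; see \cite[Sections 2 and 5]{LLS} for the weighted form). So our main result contains Theorem 1.1 of \cite{LLS}.

\begin{theorem}\label{main}
Assume \eqref{data}. A solution exists if and only if $(\Delta,\sigma,\D,A)$ is uniformly $K$-stable, and it is unique up to affine functions. If $\lambda$ is the stability constant, the solution with $u\ge u(0)=0$ has the following properties.
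\begin{itemize}
\item[(i)] The map $\nabla u$ is a diffeomorphism from $\Delta$ onto $\R^n$. With $C=C(n,K,\lambda)$,
\[
C^{-1}e^{|\nabla u|/C}\le\det(u_{ij})\le Ce^{C|\nabla u|},\qquad
|\nabla u|\le C\big(1+|\log\dist(\cdot,\p\Delta)|\big).
\]
\item[(ii)] Let $\Omega\subset\subset\Delta$ and $\alpha\in(0,1)$. Then $(u_{ij})\ge C^{-1}I$ in $\Omega$ and $\|u\|_{C^{2,\alpha}(\Omega)}\le C$, where $C$ depends only on $n,K,\lambda,\alpha$ and $\dist(\Omega,\p\Delta)$.
\item[(iii)] If also $\Omega\subset\subset\Omega'\subset\Delta$, $A\in W^{l,\infty}(\Omega')$ and $\D\in W^{l+2,\infty}(\Omega')$ with $l\ge0$, then $\|u\|_{C^{l+3,\alpha}(\Omega)}\le C$. Here $C$ depends in addition on $l$, on these two norms and on $\dist(\Omega,\p\Omega')$.
\end{itemize}
\end{theorem}

In particular, the theorem applies to polytopes that are neither rational nor simple, with arbitrary positive weights on the facets. It does not assert a smooth boundary expansion of $u$.

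One would like to assume only $K$-stability, that is, positivity of $\LL_A$ on non-affine piecewise linear convex functions. Donaldson's conjecture is the case of a Delzant polytope $P$ with its lattice boundary measure, $\D=1$ and $A=\sigma(\p P)/|P|$. We write $\LL_P$ for $\LL_A$ in this case. The conjecture is false, whether one tests with rational or with real piecewise linear functions.

\begin{theorem}\label{counter}
There are Delzant polytopes $P_1,P_2$ such that $\LL_{P_i}$ vanishes on affine functions, the K\"ahler class defined by $P_i$ contains no cscK metric, and:
\begin{itemize}
\item[(a)] $P_1$ is a lattice polytope, and $\LL_{P_1}(\varphi)>0$ for every non-affine rational piecewise linear convex $\varphi$;
\item[(b)] $\LL_{P_2}(\varphi)>0$ for every non-affine piecewise linear convex $\varphi$ with real coefficients.
\end{itemize}
\end{theorem}

Thus $P_1$ gives a smooth polarized toric variety that is $K$-polystable with respect to toric test configurations and has no cscK metric. The general Yau--Tian--Donaldson conjecture was disproved by J.~Liu \cite{LiuJ}; we know of no earlier toric counterexample. Part (a) uses a polynomial with an irrational double root, an idea due to Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman \cite{ACGT} for bundles over negatively curved bases. Our polytopes have very large dimension, which we do not estimate. We do not know whether $P_2$ can be chosen with rational vertices.

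The proof of Theorem \ref{main} runs as follows. Equation \eqref{abreu} is a linear equation for $\log(\D/\det(u_{ij}))$. In Section \ref{sec-det} we estimate the solution of this linear equation for an \emph{arbitrary} convex $u$. The estimate therefore applies to a finite dimensional approximation of the Mabuchi functional, whose minimizers are shown to converge in Section \ref{sec-conv}. Section \ref{sec-main} identifies the limit. Theorem \ref{counter} is proved in Section \ref{sec-counter}, which depends only on Section \ref{sec-stab}.

\section{Uniform stability}\label{sec-stab}

A convex $\varphi\in C(\bar\Delta)$ is \emph{normalized} if $\varphi\ge\varphi(0)=0$. We then write $\|\varphi\|_b=\int_{\p\Delta}\varphi\D\,d\sigma$.

\begin{defn}
The data $(\Delta,\sigma,\D,A)$ are \emph{uniformly $K$-stable}, with constant $\lambda\in(0,1]$, if $\LL_A$ vanishes on affine functions and $\LL_A(\varphi)\ge\lambda\|\varphi\|_b$ for all normalized $\varphi$.
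\end{defn}

It is equivalent to test only smooth $\varphi$, as in \cite{LLS}: dilate and mollify $(\varphi-\varepsilon)_+$. For normalized $\varphi$ and $0\le t<1$ we have
\begin{equation}\label{basic}
\begin{gathered}
\int_\Delta|\nabla\varphi|\le C\|\varphi\|_b,\qquad
\int_{\Delta\setminus t\Delta}\varphi\le C(1-t)\|\varphi\|_b,\\
\sup_{t\Delta}(\varphi+|\nabla\varphi|)\le C_t\|\varphi\|_b .
\end{gathered}
\end{equation}
The first inequality holds because the variation of $\varphi$ along a chord is at most the sum of its two end values. The second holds because $\varphi$ increases along rays. The third follows from the second, with $t=0$, and convexity.

\begin{lemma}\label{open}
Let $(\Delta_k,\sigma_k,\D_k,A_k)$ satisfy \eqref{data} with a fixed constant, and let their functionals $\LL_k$ vanish on affine functions. Suppose that $\Delta_k\to\Delta$ in the Hausdorff sense, $\D_kd\sigma_k\to\D d\sigma$ weakly, and $A_k\D_k1_{\Delta_k}\to A\D1_\Delta$ in $L^1$. If the limit data are uniformly $K$-stable with constant $\lambda$, then for large $k$ so are the $k$-th data, with constant $\lambda/2$.
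\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are normalized $\varphi_k$ on $\Delta_k$ with $\|\varphi_k\|_b=1$ and $\int A_k\varphi_k\D_k>1-\lambda/2$. By \eqref{basic} we may assume that $\varphi_k\to\varphi\in L^1(\Delta)$ locally uniformly, and then $\int A\varphi\D\ge1-\lambda/2$. For $t<1$ the function $\varphi^t(\xi)=\varphi(t\xi)$ is normalized, and
\[
\|\varphi^t\|_b=\lim_k\int_{\p\Delta_k}\varphi_k(t\xi)\D_k\,d\sigma_k\le1 .
\]
Hence $\int A\varphi^t\D\le1-\lambda$. Letting $t\to1$ gives a contradiction.
\end{proof}

The necessity of stability is proved as in \cite{CLS}.

\begin{lemma}\label{necessary}
If a solution exists, then the data are uniformly $K$-stable, and any two solutions differ by an affine function.
\end{lemma}

\begin{proof}
Let $u$ be a solution. By \eqref{weak}, $\LL_A$ vanishes on affine functions. Approximating a convex $\varphi\in C(\bar\Delta)$ uniformly by smooth convex functions gives
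\begin{equation}\label{fatou}
\LL_A(\varphi)\ge\int_\Delta u^{ij}\varphi_{ij}\D,
\end{equation}
where $(\varphi_{ij})$ is a measure. If stability fails, there are normalized $\varphi_k$ with $\|\varphi_k\|_b=1$ and $\LL_A(\varphi_k)\to0$. By \eqref{fatou}, every locally uniform limit of the $\varphi_k$ is affine, hence zero. Then \eqref{basic} gives $\LL_A(\varphi_k)\to1$, a contradiction.

If $v$ is another solution, then \eqref{fatou} and \eqref{weak} give
\[
\int_\Delta(u^{ij}v_{ij}+v^{ij}u_{ij})\D\le\LL_A(v)+\LL_A(u)=2n\int_\Delta\D .
\]
The expression in parentheses is at least $2n$, with equality only where $(u_{ij})=(v_{ij})$.
\end{proof}

\section{Estimates of the Determinant}\label{sec-det}

In this section the domain and the data are smooth and satisfy \eqref{data} and $\LL_A(1)=0$. Let $u\in C^\infty(\bar\Delta)$ be normalized, with $(u_{ij})>0$ on $\bar\Delta$ and $\|u\|_b\le M$. No equation is imposed on $u$. Constants depend only on $n,K,M$. Set
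\[
x=\nabla u,\quad \Delta^*=\nabla u(\Delta),\quad f(x)=\max_{\xi\in\bar\Delta}(x\cdot\xi-u(\xi)),\quad \rho=\frac{\D}{\det(u_{ij})}.
\]
We regard functions of $\xi$ also as functions of $x$. Then $\xi=\nabla f$, $\rho\,dx=\D\,d\xi$ and $\p_{x_i}=u^{ij}\p_{\xi_j}$. By \eqref{basic},
\begin{equation}\label{growth}
\frac{|x|}{2K}-C\le f(x)\le K|x| .
\end{equation}
Since cofactor matrices of Hessians are divergence free,
\begin{equation}\label{div}
\p_{\xi_j}(\D u^{ij})=\D(\log\rho)_{x_i}.
\end{equation}
So \eqref{abreu} says that $\log\rho$ solves the interior equation of the Neumann problem
\begin{equation}\label{neumann}
\p_{\xi_i}(\D u^{ij}F_{\xi_j})=-A\D\ \text{ in }\Delta,\qquad u^{ij}\nu_iF_{\xi_j}=-\sigma\ \text{ on }\p\Delta ,
\end{equation}
where $\nu$ is the outer unit normal of $\Delta$. Since $\LL_A(1)=0$, this problem has a smooth solution $F$, unique up to a constant. For Lipschitz $\varphi$ it satisfies
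\begin{equation}\label{energy}
\int_\Delta\D u^{ij}F_{\xi_i}\varphi_{\xi_j}\,d\xi=-\LL_A(\varphi).
\end{equation}
In the variable $x$, the problem reads
\begin{equation}\label{dual}
f^{ij}F_{x_ix_j}+(\log\D)_{\xi_i}F_{x_i}=-A\ \text{ in }\Delta^*,\qquad \nu\cdot\nabla_xF=-\sigma\ \text{ on }\p\Delta^*.
\end{equation}
The vector $\nu$ points strictly out of $\Delta^*$, because $u^{ij}\nu_i\nu_j>0$.

We apply the Alexandrov--Bakelman--Pucci contact set argument to $F+bf$ for two constants $b$. Similar test functions appear in \cite{CHLS,LLS,CC}; see \cite{GPS} for uniform linear estimates on K\"ahler manifolds. Put $\delta=1/(12K^3)$.

\subsection{The lower bound}

\begin{lemma}\label{lower}
Let $m_-=\min(F+4K^3|x|)$. There are constants $t<1$, $c>0$, $C$ and a set $E_-\subset t\Delta$ with $|E_-|\ge c$ on which $F\le m_-+C$.
\end{lemma}

\begin{proof}
Let $h=F+3K^2f$. For $|p|<\delta$, let $x_p$ be a minimum point of $h-p\cdot x$ on $\overline{\Delta^*}$. On the boundary,
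\[
\nu\cdot(\nabla_xh-p)=-\sigma+3K^2\,\xi\cdot\nu-p\cdot\nu\ge-K+3K-\delta>0,
\]
so $x_p$ is an interior point. There $\nabla_xh=p$ and $D_x^2h\ge0$. In particular $|\nabla_xF|\le C$, and \eqref{dual} gives $f^{ij}h_{x_ix_j}\le C$. Hence $0\le\det D_x^2h\le C\det(f_{ij})$ at $x_p$. Let $E$ be the set of all such minimum points. By the area formula,
\[
|B_\delta|\le\int_E\det D_x^2h\,dx\le C|\nabla f(E)| .
\]
So $E_-=\nabla f(E)\cap t\Delta$ has measure at least $c$ if $t$ is close enough to $1$. On $E_-$ we have $|x_p|\le C$ by \eqref{basic}. Minimality and \eqref{growth} then give $F(x_p)\le F(x)+4K^3|x|+C$ for all $x$.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{upper}
Let $m_+=\max(F+\delta|x|)$. There are constants $t<1$, $c>0$, $C$ and a set $E_+\subset t\Delta$ with $|E_+|\ge c$ on which $F\ge m_+-C$.
\end{lemma}

\begin{proof}
Now let $h=F+f/(3K^2)$, and let $x_p$ maximize $h-p\cdot x$, where $|p|<\delta$. On the boundary, $\nu\cdot(\nabla_xh-p)\le-\frac1K+\frac1{3K}+\delta<0$, so $x_p$ is interior. There $-D_x^2h\ge0$ and $-f^{ij}h_{x_ix_j}\le C$, and we obtain $E_+$ as before. On $E_+$, maximality and \eqref{growth} give $F(x_p)\ge F(x)+(2\delta-\delta)|x|-C$ for all $x$.
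\end{proof}

\begin{theorem}\label{linear}
There is $m\in\R$ such that $-C(1+|x|)\le F-m\le C-\delta|x|$ in $\Delta^*$.
\end{theorem}

\begin{proof}
It suffices to bound $m_+-m_-$ from above. Take the same $t\ge\frac12$ and $C=C_0$ in both lemmas, and suppose that $b=m_+-m_--2C_0>0$. The function $\varphi=\min\{(F-m_--C_0)_+,b\}$ equals $0$ on $E_-$ and $b$ on $E_+$. By \eqref{energy},
\[
\int_\Delta\D u^{ij}\varphi_{\xi_i}\varphi_{\xi_j}=-\LL_A(\varphi)\le Cb .
\]
Also $\int_{t\Delta}\tr(u_{ij})\le C$, by the divergence theorem and \eqref{basic}. The Poincar\'e and Cauchy--Schwarz inequalities now give
\[
cb\le\int_{t\Delta}|\nabla_\xi\varphi|
\le\Big(\int_{t\Delta}u^{ij}\varphi_{\xi_i}\varphi_{\xi_j}\Big)^{1/2}\Big(\int_{t\Delta}\tr(u_{ij})\Big)^{1/2}\le C\sqrt b .
\]
Thus $b\le C$.
\end{proof}

\section{A convergence theorem}\label{sec-conv}

We use three known results.
\begin{itemize}
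\item[(R1)] \cite{C4,U} Let $\Delta,B$ be smooth, bounded and uniformly convex. Let $\D,\rho$ be smooth and positive on their closures, with equal integrals. Then there is $u\in C^\infty(\bar\Delta)$, unique up to a constant, with $(u_{ij})>0$, $\nabla u(\Delta)=B$ and $\rho(\nabla u)\det(u_{ij})=\D$.
\item[(R2)] \cite{C1,C2,C3} Let $f$ be convex, with Monge--Amp\`ere density locally between positive constants. A contact set of $f$ with a supporting plane is either a point or has no extreme point inside the domain. If $f$ is strictly convex, it satisfies interior $C^{1,\gamma}$ estimates for some $\gamma>0$, and $C^{2,\alpha}$ estimates when the density is $C^\alpha$.
\item[(R3)] \cite[Theorem 1.1]{Le} Let $f$ be as in (R2), smooth and strictly convex. Bounded solutions of $f^{ij}F_{ij}+\mathbf b\cdot\nabla F=g$, with $\mathbf b,g$ bounded, satisfy interior H\"older estimates. This follows from the Harnack inequality proved there, which extends \cite{CG}; see also \cite[Section 3]{KLWZ}.
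\end{itemize}
The estimates in (R2) and (R3) depend only on the stated bounds, the domains and the modulus of convexity of $f$.

Assume now that the data are uniformly $K$-stable. Constants depend only on $n,K,\lambda$. Multiplying $\D$ by a constant, we assume $\int_\Delta\D=1$.

Choose smooth uniformly convex domains $\Delta_k\to\Delta$. Extend and mollify $\D$ and $A$ to get $\D_k$ and $A_k$, with $\int_{\Delta_k}\D_k=1$. Define $\D_kd\sigma_k$ by projecting $\D d\sigma$ radially to the unit sphere, mollifying, and projecting to $\p\Delta_k$. Finally add to $A_k$ an affine function, tending to zero, so that $\LL_k$ vanishes on affine functions. These data satisfy \eqref{data} with a constant depending only on $n,K$. By Lemma \ref{open} they are uniformly $K$-stable with constant $\lambda/2$ for large $k$.

Fix $0\le\chi\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. For $q\in k^{-1}\mathbb Z^n\cap B_{k-1}$ put $\chi_q(x)=\chi(k(x-q))$. Consider the simplex of all $a=(a_q)$, $a_q\ge0$, for which
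\[
\rho_a=e^{-k^2}+\sum_qa_q\chi_q
\]
has integral $1$ over $B_k$. Let $u_a$ be given by (R1) for $(\Delta_k,\D_k)$ and $(B_k,\rho_a)$. Define
\[
\Phi(a)=k^{-n}\sum_qa_q\big(\log a_q+k^{-1/2}|q|\big)+\LL_k(u_a).
\]

We compute the derivative of the last term. Let $\eta$ be a variation of $\rho_a$ with integral zero, and write $u=u_a$. By \eqref{div}, the linearization of the problem in (R1) is
\[
\p_{\xi_j}(\D_ku^{ij}\dot u_i)=-\D_k\,\eta/\rho_a\ \text{ in }\Delta_k,\qquad u^{ij}\nu_j\dot u_i=0\ \text{ on }\p\Delta_k .
\]
Indeed, $|\nabla u|=k$ on $\p\Delta_k$, so there $\nabla u\cdot\nabla\dot u=0$ and $(u^{ij}\nu_j)$ is parallel to $\nabla u$. This Neumann problem is uniquely solvable modulo constants. By the implicit function theorem, $u_a$ depends smoothly on $a$ in the closed simplex. If $F$ solves \eqref{neumann} for $u_a$, then \eqref{energy} gives
\begin{equation}\label{variation}
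\LL_k(\dot u)=\int_{\Delta_k}F\,\p_{\xi_j}(\D_ku^{ij}\dot u_i)\,d\xi=-\int_{B_k}F\eta\,dx .
\end{equation}

Let $a$ minimize $\Phi$. Put $x_0=\nabla u_a(0)$ and $u_k=u_a-u_a(0)-x_0\cdot\xi$. Let $f_k,\rho_k,F_k,\Delta_k^*$ be associated with $u_k$ as in Section \ref{sec-det}. Thus $\Delta_k^*=B_k-x_0$ and $\rho_k(x)=\rho_a(x+x_0)$.

\begin{lemma}\label{discrete}
For large $k$ we have $\|u_k\|_b\le C$ and $|x_0|\le C\sqrt k$. The additive constant in $F_k$ can be chosen so that
\begin{equation}\label{EL}
\log a_q=k^n\int F_k(x)\chi_q(x+x_0)\,dx-k^{-1/2}(|q|-|x_0|).
\end{equation}
With this choice,
\begin{equation}\label{bounds}
|F_k|\le C(1+|x|),\ \ \rho_k\le Ce^{-c|x|}\ \text{ in }\Delta_k^*,\qquad \rho_k\ge ce^{-C|x|}\ \text{ in }B_{k/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a'$ be the point of the simplex that is constant for $q\in B_1$ and zero elsewhere. By the trace and Poincar\'e inequalities,
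\[
\LL_k(u_{a'})\le C\int|\nabla u_{a'}|\D_k\,d\xi=C\int|x|\rho_{a'}\,dx\le C .
\]
Hence $\Phi(a)\le\Phi(a')\le C$.

Put $J=k^{-n}\sum a_q|q-x_0|$. Stability and \eqref{basic} give
\[
\LL_k(u_a)\ge\tfrac\lambda2\|u_k\|_b\ge2c_1\int|x-x_0|\rho_a\,dx\ge2c_1J-C .
\]
Summing the inequality $s\log s+bs\ge-e^{-b}$, with $s=a_q$ and $b=c_1|q-x_0|$, gives $k^{-n}\sum a_q\log a_q\ge-c_1J-C$. Therefore
\[
\tfrac12\LL_k(u_a)+k^{-n-1/2}\sum a_q|q|\le C .
\]
This bounds $\|u_k\|_b$ and $J$. Since $k^{-n}\sum a_q\in[\frac12,1]$, it also gives $|x_0|\le C\sqrt k$.

All $a_q$ are positive, because $s\log s$ has slope $-\infty$ at $0$. By \eqref{variation}, \eqref{EL} is the Lagrange multiplier condition, with the multiplier absorbed in $F_k$. Theorem \ref{linear} now gives
\[
ce^{m-C|q-x_0|}\le a_q\le Ce^{m-c|q-x_0|}.
\]
Summing over $q$ shows that $|m|\le C$, and \eqref{bounds} follows.
\end{proof}

\begin{theorem}\label{conv}
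Along a subsequence, $f_k\to f$ in $C^2_{loc}(\R^n)$, $F_k\to F$ in $C^1_{loc}(\R^n)$, and $\rho_k\to e^F$ locally uniformly. The limits satisfy
\begin{equation}\label{system}
\begin{gathered}
\D(\nabla f)\det(f_{ij})=e^F,\\
f^{ij}F_{x_ix_j}+(\nabla\log\D)(\nabla f)\cdot\nabla F=-A(\nabla f)\quad\text{a.e.}
\end{gathered}
\end{equation}
For every $R$ and $p<\infty$, the norms of $f$ in $C^{2,\gamma}(B_R)$, for some $\gamma>0$, and of $F$ in $W^{2,p}(B_R)$ are bounded in terms of $n,K,\lambda,R,p$.
\end{theorem}

\begin{proof}
By \eqref{bounds}, a subsequence of $f_k$ converges locally uniformly to a member $f$ of the compact class of convex functions on $\R^n$ with
\[
f(0)=0,\qquad|\nabla f|\le C,\qquad ce^{-C|x|}\le\det(f_{ij})\le C
\]
in the Alexandrov sense. Every member of this class is strictly convex. Otherwise, by (R2), some contact set would have no extreme points, and so would contain a line. The gradient image would then lie in a hyperplane, contrary to the lower bound on the determinant. By compactness, the class has a uniform modulus of convexity on each ball. So on each ball, (R2) and (R3) apply to $f_k$ for large $k$, with uniform constants.

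By \eqref{dual} and \eqref{bounds}, $\nabla f_k$ and $F_k$ are locally bounded in $C^\gamma$. Then \eqref{EL} gives $|a_q-a_{q'}|\le C_R|q-q'|^\gamma$ for $q,q'\in B_R(x_0)$. As the $\chi_q$ form a partition of unity there, $\rho_k$ is locally bounded in $C^\gamma$, and $\rho_k-e^{F_k}\to0$ locally uniformly.

Next apply (R2) to $\det D^2f_k=\rho_k/\D_k(\nabla f_k)$, and the $W^{2,p}$ estimate to \eqref{dual}. This gives the stated bounds and convergence. The maps $\nabla f_k$ converge in $C^1_{loc}$ with Jacobians locally bounded below. Hence $A_k(\nabla f_k)$ and $(\nabla\log\D_k)(\nabla f_k)$ converge in $L^1_{loc}$ to $A(\nabla f)$ and $(\nabla\log\D)(\nabla f)$, and \eqref{system} follows.
\end{proof}

\section{Proof of the Main Theorem}\label{sec-main}

By Lemma \ref{necessary}, it remains to construct a solution satisfying (i)--(iii) when the data are uniformly $K$-stable. We use the sequence of Section \ref{sec-conv}.

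\medskip\noindent\emph{The estimates.}
By \eqref{bounds}, $\int_{\Delta_k}e^{c|\nabla u_k|}\,d\xi\le C$ for some $c>0$. Let $e$ be a unit vector making an angle at most $\pi/3$ with $\nabla u_k(\xi)$. Convexity gives $|\nabla u_k(\xi+se)|\ge\frac12|\nabla u_k(\xi)|$ for $0<s<\dist(\xi,\p\Delta_k)$. Integrating over this cone, we get
\[
|\nabla u_k(\xi)|\le C\big(1+|\log\dist(\xi,\p\Delta_k)|\big).
\]
Thus the $u_k$ are equicontinuous up to the boundary. A subsequence converges to a normalized $u\in C(\bar\Delta)$, with Legendre transform $f$, and $\LL_k(u_k)\to\LL_A(u)$. The set $\nabla f(\R^n)$ is open and lies between $\Delta$ and $\bar\Delta$, so it equals $\Delta$. Hence $u\in C^2(\Delta)$ and $\nabla u=(\nabla f)^{-1}$. Statement (i) now follows from \eqref{bounds} and \eqref{system}.

The function $e^F/\D(\nabla f)$ is locally Lipschitz, so (R2) bounds $f$ in $C^{2,\alpha}_{loc}$ for every $\alpha<1$. Since $\nabla u$ is bounded on $\Omega$, this gives (ii). For (iii), work in $\nabla u(\Omega')$ and suppose that $f\in C^{j+2,\alpha}$ with $0\le j\le l$. The second equation of \eqref{system} gives $F\in W^{j+2,p}$ for all $p<\infty$. The first then gives $f\in C^{j+3,\alpha}$ by Schauder theory. Induction on $j$ proves (iii).

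\medskip\noindent\emph{The identity \eqref{weak}.}
In the variable $x$, \eqref{energy} reads
\begin{equation}\label{flux}
\int_{\Delta_k^*}\rho_k\nabla F_k\cdot(\nabla\varphi)(\nabla f_k)\,dx=-\LL_k(\varphi).
\end{equation}
Taking $\varphi=\arctan F_k$ in \eqref{energy} gives
\[
\int_{\Delta_k^*}\rho_k\,\frac{f_k^{ij}(F_k)_{x_i}(F_k)_{x_j}}{1+F_k^2}\,dx\le C .
\]
Also $\int_{B_R}\tr D^2f_k\le CR^{n-1}$, since $f_k$ is convex and uniformly Lipschitz on $\R^n$. By the Cauchy--Schwarz inequality and \eqref{bounds},
\begin{align*}
\Big(\int_{\Delta_k^*\setminus B_R}(1+|x|)\rho_k|\nabla F_k|\Big)^2
&\le C\int_{\Delta_k^*\setminus B_R}(1+|x|)^4\rho_k\tr D^2f_k\\
&\le Ce^{-cR}.
\end{align*}
We may therefore pass to the limit in \eqref{flux}, both for fixed $\varphi\in C^2(\R^n)$ and for $\varphi=u_k$. Put $\rho=e^F$, which decays exponentially and has integral $1$. Integrating by parts, we obtain
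\begin{align*}
\LL_A(\varphi)&=-\int_{\R^n}\nabla\rho\cdot(\nabla\varphi)(\nabla f)=\int_{\R^n}\rho\,\varphi_{ij}(\nabla f)f_{ij}=\int_\Delta u^{ij}\varphi_{ij}\D,\\
\LL_A(u)&=-\int_{\R^n}x\cdot\nabla\rho=n=\int_\Delta u^{ij}u_{ij}\D .
\end{align*}
This proves Theorem \ref{main}.\qed

\section{$K$-stability is not sufficient}\label{sec-counter}

We prove Theorem \ref{counter}; letters are now used with new meanings. A cscK metric on a toric manifold becomes torus invariant after an automorphism \cite{Cal}, and its symplectic potential is then a solution. By Lemma \ref{necessary}, it is enough to find polytopes as in (a) and (b) that are not uniformly $K$-stable. Convex functions on polytopes are taken to be continuous, and \emph{even} means even in each variable.

\subsection{Reduction to an interval or a square}

Let $m\in\{1,2\}$ and $Q=[-T,T]^m$. For $c>0$, $e\in\mathbb Z^m$ and $k\in\mathbb N$, we use two kinds of \emph{fibres} over $t\in Q$:
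\begin{align*}
I(t)&=\{z:\ 0\le z\le k(c+e\cdot t)\},\\
Y(t)&=\{(y,z_+,z_-):\ |y|\le cw,\ 0\le z_\pm\le100(c\pm y)\},\qquad w=\tfrac9{10}+\tfrac{e\cdot t}c .
\end{align*}
We call them segments and threefolds. The second is the polytope of a $\mathbb P^1$-bundle over $\mathbb P^1\times\mathbb P^1$ of the type studied in \cite{KS,Hw}. We always take $T$ so small that $c+e\cdot t>0$ and $0<w<1$ on $Q$.

The \emph{ratio} of a fibre is its lattice boundary measure divided by its volume. For $I(t)$ it is $2/(k(c+e\cdot t))$. For $Y(t)$ it is $g(w)/c$, where
\[
g(w)=\frac{1-w^2+w/25}{w-w^3/3}=\frac1w-\frac{1-\sqrt3/50}{\sqrt3-w}+\frac{1+\sqrt3/50}{\sqrt3+w}.
\]
The threefold plays the role of a negatively curved base, because
\begin{equation}\label{negative}
g^{(2i)}(9/10)<0\qquad\text{for all }i\ge1 .
\end{equation}
Indeed, at $w=9/10$,
\[
(\sqrt3-w)^{2i+1}g^{(2i)}(w)/(2i)!\le0.93^3-0.96+1.04\cdot0.32^3<0 .
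\]

Given a finite list of fibres, let $P$ be the polytope over $Q$ whose slice at $t$ is their product. Each coordinate ranges between two affine functions of earlier coordinates. These functions have integer slopes and never meet, so $P$ is a Delzant polytope. Let $V(t)$ be the product of the volumes and $s(t)$ the sum of the ratios. Put
\begin{equation}\label{mu}
\mu(\psi)=\int_{\p Q}\psi V\,d\sigma+\int_Q\psi V(s-a)\,dt,
\end{equation}
where the constant $a$ is fixed by $\mu(1)=0$. Then $\LL_P(\psi)=\mu(\psi)$ for functions $\psi$ of $t$ alone. We call a functional \emph{semistable} if it is nonnegative on convex functions.

\begin{lemma}\label{reduce}
Suppose that $V$ and $s$ are even and $s-a>-c_0$, where $c_0>0$ is a lower bound on $Q$ for $(1-w^2)/(cw)$ over all threefolds in the list. Then $\LL_P$ vanishes on affine functions. If $\mu$ is semistable, so is $\LL_P$. In that case every convex $\varphi$ with $\LL_P(\varphi)=0$ is the sum of an affine function and a convex $\psi(t)$ with $\mu(\psi)=0$.
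\end{lemma}

\begin{proof}
A convex function that is affine along all lines in one coordinate direction has constant slope in that direction, since the corresponding row of its Hessian vanishes. We use this twice.

First replace $\varphi$ by its average over one of the $z$-intervals. This preserves convexity, as the length of the interval is affine. It changes only the integrals over the two facets at the ends of the interval. By convexity $\LL_P(\varphi)$ does not increase. It is unchanged exactly when $\varphi$ is affine in $z$, and then $\varphi$ changes by an affine function. So we may assume that $\varphi=\varphi(t,y)$, where $y$ collects the $y$-coordinates of all threefolds. By symmetry, $\LL_P$ vanishes on affine functions of $(t,y)$, and hence on all affine functions.

Consider one threefold, with $c=1$, and a convex function $\varphi(y)$. Put $\theta(y)=g(w)(y-y^3/3)-y/25$. This function is odd, $\theta(w)=1-w^2$, and $\theta(y)/y\ge(1-w^2)/w$ for $|y|\le w$. Integrating by parts and pairing $y$ with $-y$, we get
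\[
\int_{\p Y}\varphi\,d\sigma-g(w)\int_Y\varphi=10^4\int_{-w}^w\theta\varphi'\,dy\ge\frac{1-w^2}w\int_Yy\varphi'\ge0 .
\]
For general $c$, scaling gives the factor $(1-w^2)/(cw)$.

Let $\bar\varphi(t)$ be the mean of $\varphi$ over the slice, and let $\psi(t)=\varphi(t,0)$. Convexity gives $\bar\varphi\ge\psi$ and $y\cdot\nabla_y\varphi\ge\varphi-\psi$. Summing the last display over the threefolds, we find
\[
\LL_P(\varphi)\ge\mu(\bar\varphi)+c_0\int_QV(\bar\varphi-\psi)\ge\mu(\psi)+\int_QV(s-a+c_0)(\bar\varphi-\psi).
\]
If $\mu$ is semistable, both terms on the right are nonnegative. If $\LL_P(\varphi)=0$, then $\mu(\psi)=0$ and $\bar\varphi=\psi$. The latter means that $\varphi$ is affine in $y$ on each slice, so $\varphi-\psi$ is affine.
\end{proof}

\subsection{Gaussian limits}

Fix an even integer $d\ge6$. Let $\mathcal E$ be the space of even polynomials in $t$ of degree at most $d$ that vanish at $0$. For an even function $S$, let $\mathcal JS\in\mathcal E$ be the Taylor polynomial of $S-S(0)$. A \emph{block} consists of the $2^m$ fibres obtained from one fibre, with rational $c$, by changing the signs of the entries of $e$. Its ratio is the sum of their ratios.

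\begin{lemma}\label{list}
There is a finite list of blocks with the following properties.
\begin{itemize}
\item[(1)] Its total ratio $S_*$ satisfies $\mathcal JS_*=0$.
\item[(2)] The product $W$ of its volumes, scaled so that $W(0)=1$, satisfies $-\log W=\kappa|t|^2/2+O(|t|^4)$, with $\kappa>0$ rational.
\item[(3)] It contains two copies, with $k=2$, of each of certain segment blocks $B_1,\dots,B_q$. If $S_i$ is the ratio of $B_i$ with $k=1$, then the $\mathcal JS_i$ form a basis of $\mathcal E$.
\end{itemize}
\end{lemma}

\begin{proof}
The term of degree $2i$ in the ratio $S$ of a block is $b_ic^{-2i-1}\sum(e\cdot t)^{2i}$, summed over the sign changes of $e$. Here $b_i>0$ for segments, and $b_i<0$ for threefolds by \eqref{negative}.

Suppose that a linear form $\pi\ne0$ on $\mathcal E$ is nonnegative on all the $\mathcal JS$. Let $2i$ be the highest degree on which $\pi$ is nonzero. Letting $c\to0$ for both kinds of blocks gives $\pi(\sum(e\cdot t)^{2i})=0$ for every $e\in\mathbb Z^m$. These sums span the even forms of degree $2i$, a contradiction. So the convex cone generated by the $\mathcal JS$ is all of $\mathcal E$. The same argument shows that the segment blocks span $\mathcal E$ linearly.

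Choose $B_1,\dots,B_q$ giving a basis, and write $-\sum\mathcal JS_i$ as a nonnegative combination of the $\mathcal JS$. All these vectors are rational, so the coefficients can be taken rational. Clear denominators. Since two copies of $B_i$ with $k=2$ have ratio $S_i$, we obtain (1) and (3).

Each volume is a product of positive affine functions, and the vectors $e$ of the $B_i$ span $\R^m$. So the even function $-\log W$ has a positive diagonal Hessian at $0$. If $m=2$, adjoin the list obtained by exchanging $t_1$ and $t_2$. This gives (2).
\end{proof}

Let $G(x)=e^{-|x|^2/2}$. Let $p$ be an even polynomial on $\R^m$ with $\int pG=0$, whose top degree part $p_d$ is a positive multiple of $|x|^d$. For a large integer $N$ put
\[
r_N=\sqrt{\kappa N},\qquad \delta_N=\eta Nr_N^{-d},\qquad V=W^N,\qquad s=N\Big(S_*+\sum\varepsilon_iS_i\Big),
\]
where the $\varepsilon_i$ are determined by
\[
\mathcal Js=\delta_N\big(p(r_Nt)-p(0)\big).
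\]
The coefficients of $r_N^{-d}p(r_Nt)$ are bounded. We can therefore fix a rational $\eta>0$ such that $|\varepsilon_i|\le\frac12$ for all large $N$. Define $\mu$ by \eqref{mu}. Let $\mu_N$ be its image under $x=r_Nt$, multiplied by the positive constant that makes its interior density equal to $V(s-a)/\delta_N$.

\begin{lemma}\label{gauss}
If $T$ is a small enough rational number, the following hold as $N\to\infty$, uniformly for $p$ in a bounded set with $p_d$ fixed.
\begin{itemize}
\item[(1)] The density of $\mu_N$ tends to $pG$ in $C^2_{loc}$, and $\int(1+|x|)\,d|\mu_N-pG\,dx|\to0$.
\item[(2)] If $p\ge1$ outside a ball, then for large $N$ the density of $\mu_N$ is positive outside that ball.
\item[(3)] $s-a\ge-C\delta_N$, and $\delta_N\to0$.
\item[(4)] Suppose that $N$ is large and $p-p(0)$ has rational coefficients with a common denominator at most $\exp(N^{3/2})$. Then $s$ and a constant multiple of $V$ come from a list of fibres with rational $c$, to which Lemma \ref{reduce} applies.
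\end{itemize}
\end{lemma}

\begin{proof}
For small $T$ we have $V\le e^{-|x|^2/4}$, and $V\to G$ in $C^2_{loc}$. By Taylor's theorem,
\[
\frac{s-s(0)}{\delta_N}=p(x)-p(0)+E_N(x),\qquad |E_N|\le C|t|^2|x|^d,
\]
and $E_N\to0$ in $C^2_{loc}$. Choose $T$ so that $|E_N|\le\frac12p_d$. The boundary part of $\mu_N$ is exponentially small in $N$. Hence $\mu_N(1)=0$ and dominated convergence give $(s(0)-a)/\delta_N\to p(0)$. This proves (1). Together with $(s-a)/\delta_N\ge p-\frac12p_d-o(1)$, it also gives (2) and (3).

For (4), take $N$ copies of the list in Lemma \ref{list}. We give the $2N$ copies of $B_i$ new parameters $k_1,\dots,k_{2N}$ with $\sum_l1/k_l=N(1+\varepsilon_i)$. This produces the ratio $s$, and changes the volume only by a constant factor.

Such parameters exist by Vose's theorem \cite{V}: every fraction in $(0,1)$ with denominator $b$ is a sum of $O(\sqrt{\log b})$ unit fractions. Thus $N(1+\varepsilon_i)$ is a sum of at most $3N/2$ ones and $O(N^{3/4})$ further unit fractions. Splitting $\frac1k=\frac1{2k}+\frac1{2k}$ repeatedly brings the number of terms to exactly $2N$. Finally, $c_0$ does not depend on $N$, so Lemma \ref{reduce} applies by (3).
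\end{proof}

\subsection{Proof of Theorem \ref{counter}(a)}

Take $m=1$ and $d=6$. For $|\alpha|,|\beta|\le1$ define a monic even polynomial $p$ of degree $6$ by
\[
pG=\Psi'',\qquad \Psi=\big((x^2-1)^2+\alpha+\beta x^2\big)G .
\]
For $|x|\le r_NT$ let $\Psi_N(x)=\int(x'-x)_+\,d\mu_N(x')$. As $\mu_N$ is even and has mass zero, $\Psi_N$ is even, and
\begin{equation}\label{oneD}
\mu_N(\psi)=\int\Psi_N\psi''\qquad\text{for convex }\psi .
\end{equation}
The function $\Psi_N$ is affine in $(\alpha,\beta)$, and $\Psi_N\to\Psi$ in $C^2_{loc}$ by Lemma \ref{gauss}. Since $(\Psi(1),\Psi'(1))=e^{-1/2}(\alpha+\beta,\beta-\alpha)$, the linear system
\begin{equation}\label{double}
\Psi_N(1)=\Psi_N'(1)=0
\end{equation}
has a unique solution $(\alpha_N,\beta_N)$ for large $N$, and this solution tends to $0$.

Up to a constant factor, $\Psi_N(r_Nt)$ is the even polynomial
\[
V(T)(T-t)+\int_t^T(t'-t)V(s-a)\,dt',\qquad a=\frac{V(T)+\int_0^TVs}{\int_0^TV}.
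\]
Here $V$ and $Vs$ are polynomials of degree $O(N)$. Their coefficients are rational affine functions of $(\alpha,\beta)$, with numerators and common denominator $e^{O(N)}$. Integration and evaluation at $t^2=1/(\kappa N)$ raise these sizes to at most $e^{O(N\log N)}$. By evenness, \eqref{double} is equivalent to a linear system with rational coefficients of this size. Cramer's rule shows that $\alpha_N,\beta_N$ are rational, with denominators $e^{O(N\log N)}$. Lemma \ref{gauss}(4) therefore gives a Delzant polytope $P$ with rational vertices.

For these parameters and large $N$, the function $\Psi_N$ is positive on $|x|<r_NT$ except at $x=\pm1$. Near $\pm1$ this follows from \eqref{double} and $\Psi_N''>0$. For $|x|$ beyond a fixed bound it follows from Lemma \ref{gauss}(2). On the remaining compact set it follows from $\Psi_N\to(x^2-1)^2G$.

By \eqref{oneD} and Lemma \ref{reduce}, $\LL_P$ is semistable. The convex functions on which it vanishes are exactly
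\[
\text{affine}+b_1|t-1/r_N|+b_2|t+1/r_N|,\qquad b_1,b_2\ge0 .
\]
In particular $P$ is not uniformly $K$-stable. Let $N$ be a large prime. Then $r_N$ is irrational, so no non-affine function of this form is rational piecewise linear. A suitable integer multiple of $P$ is the required $P_1$.\qed

\subsection{Proof of Theorem \ref{counter}(b)}

Now $m=2$. We construct a model whose destabilizing function has curved creases, and show that this feature survives approximation.

\medskip\noindent\emph{Step 1: the model.}
Let $\gamma$ be a smooth even function with $\gamma(x_1)=|x_1|$ for $|x_1|\ge1$ and $\gamma''>0$ on $(-1,1)$. Then $\gamma>0$. Put
\[
\psi_*=\max\{\gamma(x_1),|x_2|\},\quad \Gamma=\{|x_2|=\gamma(x_1)\},\quad Z=\{|x_1|\le1,\ |x_2|\le\gamma(x_1)\}.
\]
Choose smooth even functions $h,\chi\ge0$ with zero sets $\Gamma$ and $Z$ respectively. We require $h=(x_2^2-\gamma^2)^2$ for $|x|\le3$, and $h=(x_2^2-x_1^2)^2$ and $\chi=1$ for $|x|\ge4$. Let $H=hG\operatorname{diag}(\chi,1)$. For $\tau\in[-\frac38,\frac12]$ define the density
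\[
\mu^\tau=\p_i\p_j(H^{ij}+\tau G\delta^{ij})=\big(p_*+\tau(|x|^2-2)\big)G .
\]
For $|x|\ge4$ we compute $p_*=8|x|^2+(|x|^2-10)h\ge8|x|^2$. For Lipschitz convex $\psi$ on $\R^2$,
\begin{equation}\label{model}
\mu^\tau(\psi)=\int(H^{ij}+\tau G\delta^{ij})\psi_{ij}.
\end{equation}
We have $H^{ij}(\psi_*)_{ij}=0$, so $\mu^\tau(\psi_*)<0$ for $\tau<0$.

Conversely, let $\psi$ be even and convex with $H^{ij}\psi_{ij}=0$. It is affine on each of the four components of $\R^2\setminus(\Gamma\cup Z)$, and affine in $x_2$ on $Z$. By evenness it equals $\alpha+\beta|x_2|$ where $|x_2|\ge\gamma$, and is independent of $x_2$ where $|x_2|\le\gamma$. By continuity,
\begin{equation}\label{kernel}
\psi=\alpha+\beta\psi_* .
\end{equation}

\medskip\noindent\emph{Step 2: approximation by polytopes.}
Choose $C_0$ so that $p_*-4|x|^2+C_0\ge1$, and let $v$ be the square root of this function. Then $v\sqrt G$ is a Schwartz function. Since Hermite functions span a dense subspace of the Schwartz space, there are even rational polynomials $v_j$ with $v_j\sqrt G\to v\sqrt G$ in that space. Put
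\[
p^{(j)}=v_j^2+\tfrac72|x|^2+\epsilon_j|x|^{d_j}-C_j .
\]
Here $d_j\ge6$ is even and exceeds $2\deg v_j$, the number $\epsilon_j>0$ is rational and very small, and $C_j$ is fixed by $\int p^{(j)}G=0$. Then $p^{(j)}G\to\mu^{-1/2}$ in the Schwartz space, and $p^{(j)}\ge3|x|^2-C$ uniformly in $j$.

Apply Lemma \ref{gauss} to $p^{(j)}$, with $T\le\frac12$. Adjoin the four segments of lengths $k(c\pm t_i)$, $i=1,2$, where $c\in[1,2]$ is now real and $k=\lceil4/(r_N^2\delta_N)\rceil$. Note that $k\to\infty$, since $d_j\ge6$. Up to a constant, these segments multiply $V$ by $\prod_i(1-t_i^2/c^2)$. They add to $(s-s(0))/\delta_N$ the function
\[
\frac4{kr_N^2\delta_N}\sum_i\frac{x_i^2}{c(c^2-t_i^2)},
\]
which lies between $0$ and $2|x|^2$ and tends to $c^{-3}|x|^2$ in $C^2_{loc}$. So the proof of Lemma \ref{gauss}(1)--(3) applies, uniformly in $c$, with limit polynomial $p^{(j)}+c^{-3}(|x|^2-2)$.

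Put $\tau=c^{-3}-\frac12$ and take $N=N_j$ large. We obtain Delzant polytopes $P_j^\tau$, continuous in $\tau\in[-\frac38,\frac12]$, to which Lemma \ref{reduce} applies. Their rescaled measures $\mu_j^\tau$ live on squares that exhaust $\R^2$. Uniformly in $\tau$, they converge to $\mu^\tau$ in the sense of Lemma \ref{gauss}(1). All their densities, and those of the $\mu^\tau$, are positive outside one fixed ball $B$ centred at $0$.

\medskip\noindent{\bf Claim.} \emph{Suppose that, along a subsequence, $\tau_j\to\tau\ge0$ and $\psi_j$ are non-affine convex functions with $\mu_j^{\tau_j}(\psi_j)\le0$. Then $\tau=0$. After averaging over reflections, adding constants and multiplying by positive constants, a subsequence of $\psi_j$ converges locally uniformly to $\psi_*$.}

\medskip\noindent{\bf Proof of Claim.}
We may assume that $\psi_j$ is even and $\psi_j\ge\psi_j(0)=0$. It does not vanish identically on $B$, since otherwise $\mu_j^{\tau_j}(\psi_j)>0$. Scale it so that $\sup_B\psi_j=1$. Its integral against $\mu_j^{\tau_j}$ outside $B$ is then bounded. So the $\psi_j$ are bounded in $L^1_{loc}$, and a subsequence converges locally uniformly to a non-affine even convex $\psi$. By Fatou's lemma, $\mu^\tau(\psi)\le0$.

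For $B_R\supset B$, let $\psi^R$ be the supremum of the affine functions supporting $\psi$ at points of $B_R$. It is Lipschitz, $\psi^R\le\psi$, and $\psi^R=\psi$ on $B_R$. By \eqref{model},
\[
0\ge\mu^\tau(\psi)\ge\mu^\tau(\psi^R)\ge\int_{B_R}(H^{ij}+\tau G\delta^{ij})\psi_{ij}.
\]
Hence $\tau=0$, and \eqref{kernel} holds with $\beta>0$. The claim follows.

\medskip\noindent\emph{Step 3: the choice of $\tau$.}
For large $j$, the measure $\mu_j^{1/2}$ is semistable by the Claim, while $\mu_j^{-3/8}(\psi_*)<0$. Let $\tau_j>-\frac38$ be the smallest $\tau$ for which $\mu_j^\tau$ is semistable, and write $\mu_j=\mu_j^{\tau_j}$. Testing with $\psi_*$ gives $\liminf\tau_j\ge0$. By Lemma \ref{reduce}, the functional of $P_j^{\tau_j}$ is semistable. This polytope is a limit of polytopes whose functionals are not semistable, so by Lemma \ref{open} it is not uniformly $K$-stable.

\medskip\noindent\emph{Step 4: no piecewise linear function destabilizes.}
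We show that $P_2=P_j^{\tau_j}$ satisfies (b) for large $j$. If not, Lemma \ref{reduce} gives, for infinitely many $j$, a non-affine piecewise linear convex $\psi_j$ with $\mu_j(\psi_j)=0$. By the Claim we may assume that $\tau_j\to0$, that $\psi_j$ is even, and that $\psi_j\to\psi_*$ locally uniformly.

Let $M_j(x_1,r)$ be the integral of the density of $\mu_j$ over $0\le x_2\le r$. The corresponding integral for $\mu^0$ equals, on $Z$,
\[
M(x_1,r)=\p_2(hG)(x_1,r)=r(r^2-\gamma^2)(4+\gamma^2-r^2)\,G .
\]
The smooth function $M/r$ is negative for $0\le r<\gamma$ and has a simple zero at $r=\gamma$. Also $M_j/r\to M/r$ in $C^2_{loc}$. By the implicit function theorem there are $\epsilon>0$ and functions $\gamma_j\to\gamma$ in $C^2[-\frac12,\frac12]$ such that, for large $j$,
\begin{equation}\label{sign}
\operatorname{sign}M_j(x_1,r)=\operatorname{sign}(r-\gamma_j(x_1))\qquad(|x_1|\le\tfrac12,\ 0<r\le\gamma(x_1)+\epsilon).
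\end{equation}
Moreover $\gamma_j$ is strictly convex, and the density of $\mu_j$ is negative on $[-\frac12,\frac12]\times\{0\}$.

Since $\psi_j(\cdot,0)\to\gamma$, for large $j$ this function has two consecutive break points $b_1<b_2$ in $(-\frac12,\frac12)$. Let $\ell(x_1)$ be the affine function that it equals between them. By evenness and convexity, $\psi_j\ge\ell$ everywhere, and
\[
Z_j=\{\psi_j=\ell\}=\{b_1\le x_1\le b_2,\ |x_2|\le\varrho(x_1)\},
\]
with $\varrho\ge0$ continuous and concave. We have $\varrho\le\gamma+\epsilon$, because $\psi_j\to\psi_*$.

If $\varrho\equiv0$, then for small $\varepsilon>0$ the function $\max\{\psi_j,\ell+\varepsilon\}$ exceeds $\psi_j$ only where the density is negative. This contradicts semistability. So $\varrho>0$ on $(b_1,b_2)$, and $\ell$ is one of the affine pieces of $\psi_j$.

Let $\tilde\psi$ be the maximum of the other pieces. For any convex $\theta$ and $\varepsilon>0$ we have $\mu_j(\max\{\ell+\varepsilon\theta,\tilde\psi\})\ge0=\mu_j(\psi_j)$. Differentiating at $\varepsilon=0$ gives
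\begin{equation}\label{cell}
\int_{Z_j}\theta\,d\mu_j\ge0 .
\end{equation}
Take $\theta=(b_1+\varepsilon-x_1)_+$ with $\varepsilon$ small. Then \eqref{sign} and \eqref{cell} force $\varrho(b_1)\ge\gamma_j(b_1)$. In the same way, $\varrho(b_2)\ge\gamma_j(b_2)$. As $\varrho$ is concave and $\gamma_j$ is strictly convex, $\varrho>\gamma_j$ on $(b_1,b_2)$. By \eqref{sign}, $\mu_j(Z_j)>0$, which contradicts \eqref{cell} with $\theta=-1$. This completes the proof of Theorem \ref{counter}.\qed

\end{document}
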